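# The cork theorem fails for non-simply-connected 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any two homeomorphic closed simply connected smooth 4-manifolds differ by a cork twist. We show that this is false without simple connectivity, even for oriented manifolds joined by a smooth s-cobordism that is topologically a product. We construct a closed oriented 4-manifold with infinitely many smooth structures, all s-cobordant in this way, no two of which are related by any finite sequence of cork twists. Relative to the boundary, the failure already occurs with fundamental group $\mathbb Z$. We also show that no finite set of corks accounts for all the closed exotic pairs that do differ by a cork twist.

## 1. Introduction

In this paper a *cork* is a compact contractible smooth 4-manifold $C$ with an orientation-preserving diffeomorphism $f$ of $\partial C$, of any order. A *cork twist* cuts out an embedded copy of $C$ and reglues it by $f$. Diffeomorphisms between 4-manifolds are allowed to reverse orientation.

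The cork theorem of Curtis–Freedman–Hsiang–Stong [CFHS] and Matveyev [Ma] says that a smooth h-cobordism between closed simply connected 4-manifolds is a product outside a contractible piece, so that its ends differ by a cork twist. It underlies the program of describing exotic structures by explicit corks, such as Wakamaki's cork in $\mathbb{CP}^2\#8\overline{\mathbb{CP}}{}^2$ [Wk]. Two questions determine the reach of this program.

**Do corks account for all exotic structures?** In the simply connected case they do. This holds also for manifolds with connected boundary (see [L2]), and for finite families with a single cork [MeS]. There are nonorientable exotic pairs that are not stably diffeomorphic [CS, Kr], and hence not related by corks. That obstruction vanishes for orientable manifolds [G] and for smoothly s-cobordant ones. The exotic aspherical 4-manifolds of Davis–Hayden–Huang–Ruberman–Sunukjian [DHHRS] are cork twists. I know of no earlier homeomorphic, smoothly s-cobordant pair shown not to be related by corks.

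**Where corks suffice, do finitely many suffice?** Tange [T] and Yasui [Y] showed that twisting one fixed embedded piece cannot in general produce all smooth structures. Letting the embedding vary, Ladu [L2] proved that none of the Akbulut–Yasui corks $W_n$ is universal for closed simply connected manifolds, and that no cork is universal for manifolds with boundary. These results leave open whether one cork could serve for all closed manifolds.

We answer both questions negatively for closed oriented 4-manifolds. The first answer covers much more than cork twists.

**Definition.** Let $P\subset \operatorname{int}X$ be a compact smooth codimension-zero submanifold such that every loop in $P$ is null-homotopic in $X$. A *local change along $P$* replaces the smooth structure of $X$ by any other that agrees with it outside a compact subset of $\operatorname{int}P$. Two smooth 4-manifolds are *locally equivalent* if a finite sequence of local changes makes one diffeomorphic to the other.

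This is an equivalence relation. Every cork twist is a local change, because $f$ extends to a homeomorphism of $C$ [FQ]. So is the replacement of any simply connected piece by a piece homeomorphic to it rel boundary.

**Theorem A.** *There are closed oriented smooth 4-manifolds $X_0,X_1,X_2,\dots$ such that:*

1. *any two are joined by a smooth s-cobordism that is homeomorphic to a product, so all are homeomorphic;*
2. *no two are locally equivalent. In particular, no two are related by a finite sequence of cork twists.*

**Corollary.** *The fishtail neighborhood, which has fundamental group $\mathbb Z$, has infinitely many smooth structures that are smoothly s-cobordant rel boundary, such that no sequence of local changes makes one diffeomorphic rel boundary to another.*

**Theorem B.** *For every finite set $\mathcal C$ of corks there are closed oriented aspherical 4-manifolds $X$ and $X^*$ that differ by a single cork twist, with $f$ an involution, but are not related by any finite sequence of twists along members of $\mathcal C$. The members of $\mathcal C$ may be embedded arbitrarily and with either orientation.*

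The closed examples have infinite fundamental group. The universal cork conjecture for closed *simply connected* manifolds [L2] is not settled here.

**The idea of Theorem A.** We perform Fintushel–Stern knot surgery [FS] in a fishtail neighborhood, using a knot $K$ of Alexander polynomial one. The homeomorphism type does not change. In the infinite cyclic cover, however, $K$ remains visible as a cross-section arbitrarily far out. A local change lifts to disjoint compact pieces, so it can be switched off far away. A surface of small genus, found after any local changes, therefore yields such a surface in a 4-manifold bounded by a surgery on $K$. Correction terms rule this out, whatever the smooth structure inside.

To pass to closed manifolds we use Davis's reflection trick. We follow [DHHRS] in marking a homology class by a $\mathbb Z^2$ subgroup. Theorem B combines the same covering argument with the h-cobordisms of Morgan and Szabó [MS].

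## 2. Two tools

### The reflection trick

Let $M$ be a compact connected oriented smooth 4-manifold with nonempty connected boundary. Choose a flag-no-square triangulation of $\partial M$ [PS]. Let $W$ be its right-angled Coxeter group and $\Gamma=[W,W]$. Davis's construction [D] has the following properties; see [DHHRS, §§3 and 5].

* **(D1)** There is an oriented smooth 4-manifold $\mathcal D=\mathcal D(M)$ tiled by *chambers*, each a copy of $M$ or $-M$, which $W$ permutes simply transitively. The finite-index subgroup $\Gamma$ acts freely, and $Q(M)=\mathcal D/\Gamma$ is closed, smooth and oriented. If $M$ is aspherical, so is $Q(M)$.
* **(D2)** $\mathcal D$ is exhausted by unions $\mathcal D_n$ of $n$ chambers, where $\mathcal D_{n+1}$ is the boundary connected sum of $\mathcal D_n$ and one more chamber. Hence $\pi_1\mathcal D$ is the free product of the chamber groups, and $H_2(\mathcal D)$ is the direct sum of the second homology groups of the chambers.
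* **(D3)** $\Gamma$ is torsion-free and word hyperbolic, so it contains no $\mathbb Z^2$.

Property (D2) is usually stated in the PL category. In dimension four it follows that $\operatorname{int}\mathcal D_n$ is diffeomorphic to the interior of the smooth boundary sum, compatibly up to homotopy with the inclusions of the chambers.

The next lemma is proved in [DHHRS] when $\pi_1M=\mathbb Z^2$.

**Lemma 2.1.** *Every subgroup $\Pi\cong\mathbb Z^2$ of $\pi_1Q(M)$ lies in $\pi_1\mathcal D$, and is conjugate there into the group of one chamber.*

*Proof.* Suppose the image of $\Pi$ in $\Gamma$ is nontrivial. By (D3) it is infinite cyclic. So $\Pi$ contains an element $k\ne1$ of $\pi_1\mathcal D$ and an element whose image $\gamma\in\Gamma$ has infinite order. Represent $k$ by a loop $\lambda$ in some $\mathcal D_n$. Since $\Pi$ is abelian, $\gamma^i\lambda$ is freely homotopic to $\lambda$ in $\mathcal D$ for all $i$.

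For large $i$, the sets $\gamma^i\mathcal D_n$ and $\mathcal D_n$ have no chamber in common. The group $\pi_1(\gamma^i\mathcal D_n)$ is generated by loops freely homotopic into its chambers. The retraction $\pi_1\mathcal D\to\pi_1\mathcal D_n$ that kills all other chamber groups therefore kills $\gamma^i\lambda$. It does not kill $\lambda$, a contradiction.

Thus $\Pi\subset\pi_1\mathcal D$, and the Kurosh subgroup theorem finishes the proof. ∎

### Switching off distant changes

**Lemma 2.2.** *Let $X'$ be obtained from a closed 4-manifold $X$ by finitely many local changes. Let $\widehat X\to X$ be a covering, and let $\widehat X'$ be the same space with the smooth structure lifted from $X'$. Every compact $S\subset\widehat X$ lies in a compact $S^+\subset\widehat X$ with the following property.*

*Let $j$ be a smooth embedding of a neighborhood of $S^+$ in $\widehat X$ into the interior of a smooth 4-manifold $Z$. Then there is a smooth structure $Z'$ on $Z$, unchanged near $\partial Z$, such that $j$ smoothly embeds a neighborhood of $S$ in $\widehat X'$ into $Z'$. If the local changes are twists along corks from a set $\mathcal C$, then $Z'$ is obtained from $Z$ by finitely many twists along corks from $\mathcal C$.*

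*Proof.* Let the changes be made along $P_1,\dots,P_r$ in turn, and let $\widehat X^i$ carry the lifted structure after $i$ changes. Since loops in $P_i$ are null-homotopic in $X$, the preimage of $P_i$ is a locally finite disjoint union of copies of the components of $P_i$. Call these its *lifts*.

Put $S_r=S$. Let $S_{i-1}$ be the union of $S_i$ and the finitely many lifts of $P_i$ that meet $S_i$. Put $S^+=S_0$ and $Z^0=Z$.

Suppose that $j$ is a smooth embedding from $\widehat X^{i-1}$ to $Z^{i-1}$ near $S_{i-1}$. For each lift of $P_i$ meeting $S_i$, use $j$ to transport its new smooth structure to $Z^{i-1}$. Call the result $Z^i$. The remaining lifts of $P_i$ form a closed set disjoint from $S_i$. Hence $j$ is a smooth embedding from $\widehat X^i$ to $Z^i$ near $S_i$. Take $Z'=Z^r$. ∎

## 3. Knot surgery in a fishtail

Let $K\subset S^3$ be a knot, with exterior $E_K$, meridian $m$ and longitude $\ell$. Write $U$ for the unknot and $S^1=\mathbb R/\mathbb Z$. Give $S^1\times E_K$ the product orientation. Its boundary is a 3-torus, in which a linear circle has a translation-invariant *product framing*. Define
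$$F_K=(S^1\times E_K)\cup(\text{a 2-handle along }\{\tfrac12\}\times m),$$
with framing $-1$ relative to the product framing. Then $F_U$ is the fishtail neighborhood, and $F_K$ is a knot surgery on it.

Let $T_0$ be a torus minus an open disk, and $B=T_0\times D^2$. Define
$$M_K=F_K\cup B,$$
where $\partial T_0\times D^2$ is attached along $\{0\}\times\ell$ with the product framing. The boundaries of $F_K$ and $M_K$ do not depend on $K$.

The 2-handle kills $\pi_1E_K$. Therefore
$$\pi_1F_K=\langle t\rangle\cong\mathbb Z,\qquad \pi_1M_K=\langle t\rangle*A,$$
where $A\cong\mathbb Z^2$ is the image of $\pi_1B$. From now on $K$ has Alexander polynomial one.

**Lemma 3.1.** *There is a smooth s-cobordism rel boundary from $F_K$ to $F_U$ that is homeomorphic to a product.*

*Proof.* By Freedman's theorem [FQ, 11.7B], $K$ bounds a flat topological disk in the 4-ball whose exterior $E$ has fundamental group $\mathbb Z$, generated by $m$. The boundary of $E$ is the union of $E_K$ and a solid torus in which $\ell$ bounds a disk, that is, a copy of $E_U$. So $E$ is a topological cobordism from $E_K$ to $E_U$ with side $T^2\times I$. Both ends include by homology isomorphisms.

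Let $\Omega$ be the union of $S^1\times E$ and $(\text{2-handle})\times I$, attached along the side. This is a cobordism rel boundary from $F_K$ to $F_U$, and both ends include by isomorphisms on $\pi_1=\langle t\rangle$. By excision, the universal covers satisfy
$$H_*(\widetilde\Omega,\widetilde F_K)=H_*(\mathbb R\times E,\mathbb R\times E_K)=0,$$
and likewise for $F_U$. So $\Omega$ is an h-cobordism. Since $\mathrm{Wh}(\mathbb Z)=0$ it is an s-cobordism, and since $\mathbb Z$ is a good group it is a topological product [FQ, 7.1A].

The Kirby–Siebenmann invariant of $E$ rel boundary vanishes, because it is additive and $E\cup(D^2\times D^2)$ is the 4-ball. The invariant of $S^1\times E$ rel boundary is its pullback, so it vanishes too. As $S^1\times E$ has dimension five, the smooth structure on its boundary extends over it [KS]. This smooths $\Omega$. ∎

**Lemma 3.2.** *$F_K$ embeds smoothly in a homotopy 4-sphere. Hence so does $-F_K$.*

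*Proof.* Take the standard torus in the equator $S^3\subset S^4$, with its evident normal framing. A $(1,\pm1)$ curve on it is an unknot on which the torus induces the framing $\pm1$. Push this curve to the upper side of a tubular neighborhood of the torus. There it bounds a standard disk in the upper hemisphere. For one of the two signs, a neighborhood of this disk is a 2-handle with framing $-1$ relative to the product framing. Thus $F_U\subset S^4$. By Lemma 3.1, replacing $F_U$ by $F_K$ gives a manifold homeomorphic to $S^4$. ∎

The universal cover $\widetilde F_K$ is $\mathbb R\times E_K$ with a 2-handle along $\{i+\frac12\}\times m$ for each integer $i$. For an integer $L\geq1$, let $F^L\subset\widetilde F_K$ be the union of $[-L,L]\times E_K$ and its $2L$ handles. It is simply connected, and $H_2(F^L)$ is generated by the differences of the handles.

Write $F^L\cup B$ for the result of attaching one copy of $B$ along $\{0\}\times\ell$. Then
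$$H_2(F^L\cup B)=H_2(F^L)\oplus\mathbb Zv,$$
where $v$ is the class of the union of $T_0$ and a Seifert surface in $\{0\}\times E_K$.

Let $\operatorname{Tr}_L(K)$ be the 4-ball with a 2-handle attached along $K$ with framing $L$. Its boundary is $S^3_L(K)$, and its second homology is generated by a class $u$ with $u^2=L$.

**Lemma 3.3.** *There are orientation-preserving smooth embeddings*
$$F^L\subset \#_{2L}\overline{\mathbb{CP}}{}^2,\qquad F^L\cup B\subset \operatorname{int}\big(\operatorname{Tr}_L(K)\,\#\,2L\,\overline{\mathbb{CP}}{}^2\big).$$
*In both, $H_2(F^L)$ maps into the span of the differences of the exceptional classes $e_i$, $-L\le i<L$. In the second, $v$ maps to $u-e_0-\dots-e_{L-1}$.*

*Proof.* Fix $p\in K$. In $[-L,L]\times S^3$, the circle $\{i+\frac12\}\times m$ bounds a meridian disk that meets the annulus $[-L,L]\times K$ transversely at $(i+\frac12,p)$. Blow up these $2L$ points, using local complex coordinates in which the annulus and the disk are the two axes. Choose the coordinates to be translates of one another.

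The proper transforms of the disks are disjoint from the proper transform $\Lambda$ of the annulus, and they have framing $-1$. Their neighborhoods, together with $[-L,L]\times E_K$, form a copy of $F^L$ disjoint from $\Lambda$. The difference of two handles represents the difference of two exceptional classes. Capping both ends with balls gives the first embedding.

For the second, cap the end $-L$ with a ball, attach an $L$-framed 2-handle along $\{L\}\times K$, and add a collar. The result is $\operatorname{Tr}_L(K)\#2L\overline{\mathbb{CP}}{}^2$. The circle $\{0\}\times\ell$ now bounds a disk $\Delta$ with interior disjoint from $F^L$. This disk runs radially from $\{0\}\times\ell$ to $\{0\}\times K$, follows $\Lambda$ up to level $L$, and ends with the core of the new handle.

The union of $\Delta$ and a Seifert surface represents $u-e_0-\dots-e_{L-1}$, which has square zero. So $\Delta$ induces the same framing on $\ell$ as the Seifert surface does, namely the product framing. Add a trivial handle to $\Delta$. A tubular neighborhood of the resulting punctured torus is the required copy of $B$. ∎

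## 4. Proof of Theorem A

### A genus bound that ignores the smooth structure

We use two results from Heegaard Floer theory, with $\mathbb Z/2$ coefficients.

Behrens and Golla [BG] define a rational number $\underline d(Y,\mathfrak t)$ for each closed oriented 3-manifold with a torsion spin$^c$ structure. It is additive under connected sum, and it equals the Ozsváth–Szabó correction term $d$ on rational homology spheres. If $(Z_0,\mathfrak s)$ is a compact smooth negative semidefinite spin$^c$ 4-manifold with connected boundary $(Y,\mathfrak t)$, and $\mathfrak t$ is torsion, then [BG, Theorem 1.1]
$$c_1(\mathfrak s)^2+b^-(Z_0)\le4\underline d(Y,\mathfrak t)+2b_1(Y).\tag{1}$$

A knot $K$ has integer invariants $V_s=V_s(K)\ge0$ with $V_{s+1}\ge V_s-1$. The correction terms of $S^3_L(K)$ are the numbers
$$\frac{L-1}4-\frac{s(L-s)}L-2V_s,\qquad 0\le s\le L/2;$$
see [Ra] and [NW, Proposition 1.6]. In this range $s(L-s)/L\ge s/2$, and $V_s\ge\max(0,V_0-s)$. Hence, for every $\mathfrak t$,
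$$d(S^3_L(K),\mathfrak t)\le\frac{L-1}4-\frac{V_0(K)}2.\tag{2}$$

Let $\Sigma_g$ be the closed oriented surface of genus $g$, and $\mathfrak t_0$ the torsion spin$^c$ structure on $\Sigma_g\times S^1$. Put
$$\kappa(g)=2\underline d(\Sigma_g\times S^1,\mathfrak t_0)+2g+1.$$
All that matters is that this number depends only on $g$.

**Lemma 4.1.** *Let $Z$ be a compact simply connected smooth 4-manifold with $b^+=1$ and boundary $S^3_L(K)$. Let $c\in H^2(Z)$ be characteristic, with $c^2-\sigma(Z)=L-1$. Let $\Sigma\subset \operatorname{int}Z$ be a smooth closed connected oriented surface of genus $g$ with $[\Sigma]\neq0$ rationally, $[\Sigma]^2=0$ and $c[\Sigma]=0$. Then $V_0(K)\le\kappa(g)$.*

*Proof.* Remove from $Z$ a tubular neighborhood of $\Sigma$ and a neighborhood of an arc joining it to $\partial Z$. The result $Z_0$ has boundary $S^3_L(K)\#(\Sigma_g\times S^1)$.

The image of $H_2(Z_0;\mathbb Q)$ in $H_2(Z;\mathbb Q)$ is $[\Sigma]^\perp$. The form of $Z$ is nondegenerate with $b^+=1$, and $[\Sigma]$ is a nonzero isotropic vector. So $Z_0$ is negative semidefinite, with $b^-(Z_0)=b_2(Z)-2=-\sigma(Z)$.

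Choose $\mathfrak s$ with $c_1(\mathfrak s)=c$. Since $c[\Sigma]=0$, it restricts to $\mathfrak t_0$ on $\Sigma_g\times S^1$. Also the rational dual of $c$ lies in $[\Sigma]^\perp$, so $c|_{Z_0}$ has square $c^2$. Now (1), additivity and (2) give
$$L-1\le\big(L-1-2V_0(K)\big)+4\underline d(\Sigma_g\times S^1,\mathfrak t_0)+2(2g+1).$$
This is the claim. ∎

### The closed manifolds

Fix one flag-no-square triangulation of $\partial M_K=\partial M_U$, and put $X_K=Q(M_K)$.

Call a smoothly embedded closed connected oriented surface $\Sigma$ in a 4-manifold $X$ *toral* if:

* its normal bundle is trivial;
* the image $\Pi$ of $\pi_1\Sigma$ in $\pi_1X$ is isomorphic to $\mathbb Z^2$;
* $[\Sigma]$ maps to a nonzero element of $H_2(\Pi)\cong\mathbb Z$.

Diffeomorphisms of either orientation preserve this notion. The union of $T_0$ and a minimal genus Seifert surface, taken in one chamber, is a toral surface of genus $g(K)+1$ in $X_K$.

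**Proposition 4.2.** *If a manifold locally equivalent to $X_K$ contains a toral surface of genus $g$, then $V_0(K)\le\kappa(g)$.*

*Proof.* Let $X'$ be obtained from $X_K$ by local changes, and let $\Sigma\subset X'$ be toral of genus $g$.

*Step 1: a cover.* For $\mathcal D=\mathcal D(M_K)$ we have
$$\pi_1\mathcal D=\mathop{*}_w\big(\langle t_w\rangle*A_w\big),$$
where $w$ runs over the chambers. By Lemma 2.1 and the Kurosh theorem, $\Sigma$ lifts to $\mathcal D$, and its group is conjugate to a finite-index subgroup of some $A_w$. Label that chamber $0$. Reversing the orientation of $\mathcal D$ if necessary, assume that it is a positively oriented copy of $M_K$.

Let $G=\langle t_0\rangle*(\mathop{*}_wA_w)$, and let $\rho:\pi_1\mathcal D\to G$ kill each $t_w$ with $w\ne0$. Let $\widehat X\to\mathcal D$ be the cover corresponding to $\rho^{-1}(A_0)$. It is also a cover of $X_K$, and $\Sigma$ lifts to a surface $\widehat\Sigma\subset\widehat X$. The homomorphism $\rho:\pi_1\widehat X\to A_0$ induces
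$$\deg:H_2(\widehat X)\to H_2(A_0)\cong\mathbb Z,$$
and $\deg[\widehat\Sigma]\neq0$ because $\Sigma$ is toral.

Apply Lemma 2.2 to $S=\widehat\Sigma$, obtaining a compact set $S^+$. Steps 2 and 3 use the original smooth structure, lifted from $X_K$.

*Step 2: a neighborhood of $S^+$.* Choose $n$ so that $\mathcal D_n$ contains chamber $0$ and $S^+$ lies over $\operatorname{int}\mathcal D_n$. By (D2), we may regard $\mathcal D_n$ as its chambers joined by 1-handles, with feet on the pieces $\pm F_K$.

The fiber of the cover is the $G$-set $G/A_0$. On this set $t_w$ acts trivially for $w\ne0$. Conjugates of distinct free factors intersect trivially, so $\langle t_0\rangle$ and the $A_w$ with $w\neq0$ act freely. Free factors are malnormal, so $A_0$ fixes one point and acts freely on the rest. The preimage of $\mathcal D_n$ is therefore assembled from:

* positively oriented copies of $\widetilde F_K$, lying over chamber $0$;
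* copies of $\pm F_K$, lying over the other chambers;
* exactly one copy of $B$, attached to one of the $\widetilde F_K$ along a circle that we may take to be $\{0\}\times\ell$;
* copies of $\widetilde T_0\times D^2$, where $\widetilde T_0$ is the plane minus a lattice of open disks;
* 1-handles.

We choose a compact neighborhood $N$ of $S^+$ as follows. Take the copy of $B$ and the 1-handles meeting $S^+$. In each $\widetilde T_0\times D^2$ meeting $S^+$, take $\Theta\times D^2$, where $\Theta\subset\widetilde T_0$ is a sufficiently large disk with holes. Finally take finitely many copies of $\pm F_K$ and of $F^L\subset\widetilde F_K$, with one large $L$. Take enough of them to cover the rest of a neighborhood of $S^+$ and all attaching regions of the pieces already chosen.

Each $\Theta\times D^2$ is attached along all boundary circles of $\Theta$ except the outer one. The surface $\Theta$ consists of collars of those circles joined by bands. So attaching $\Theta\times D^2$ amounts to attaching 1-handles. Thus **$N$ is obtained by attaching 1-handles to a disjoint union of one $F^L\cup B$, some copies of $F^L$, and some copies of $\pm F_K$.** Every copy of $F^L$ is positively oriented.

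*Step 3: an embedding of $N$.* Embed each of these pieces as in Lemma 3.2 or 3.3. Form the connected sum of the targets, away from the pieces:
$$Z=\operatorname{Tr}_L(K)\ \#\ k\,\overline{\mathbb{CP}}{}^2\ \#\ (\text{homotopy spheres}).$$
Each piece has connected boundary, so the complement of the pieces is connected. Since $N$ is oriented, its 1-handles can be embedded along disjoint arcs in this complement. We obtain a smooth embedding $j:N\to\operatorname{int}Z$.

Define $c\in H^2(Z)$ by $c(u)=L$ and $c(e)=1$ for each of the $k$ exceptional classes $e$. This class is characteristic, and
$$c^2-\sigma(Z)=(L-k)-(1-k)=L-1.$$
The group $H_2(N)$ is the direct sum of the second homology groups of the pieces. The classes from $\pm F_K$ map to zero in $Z$. The class $c$ vanishes on differences of exceptional classes and on $u-e_0-\dots-e_{L-1}$. So $c$ vanishes on all of $j_*H_2(N)$.

The fundamental groups of the pieces $F^L$ and $\pm F_K$ map trivially to $A_0$, so $\deg$ vanishes on their homology. Hence $[\widehat\Sigma]\in H_2(N)$ has nonzero $v$-coefficient. It follows that $j_*[\widehat\Sigma]$ has nonzero $u$-coefficient.

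*Step 4: conclusion.* Lemma 2.2 gives a smooth structure $Z'$ on $Z$, with the same boundary, in which $j(\widehat\Sigma)$ is a smooth surface of genus $g$ with trivial normal bundle. The other hypotheses of Lemma 4.1 are topological and were checked in Step 3. That lemma, applied to $Z'$, gives $V_0(K)\le\kappa(g)$. ∎

**Proof of Theorem A.** Let $J$ be the untwisted positive Whitehead double of the right-handed trefoil. The connected sum $\#_kJ$ has Alexander polynomial one. Up to an acyclic summand, its knot Floer complex is that of the torus knot $T_{2,2k+1}$ [HKL]. Hence $V_0(\#_kJ)=\lceil k/2\rceil$.

Put $K_0=U$. Choose $K_1,K_2,\dots$ inductively among the knots $\#_kJ$ so that
$$V_0(K_n)>\kappa\big(g(K_i)+1\big)\quad\text{for all }i<n,$$
and let $X_n=X_{K_n}$.

For $i<n$, the manifold $X_i$ contains a toral surface of genus $g(K_i)+1$. By Proposition 4.2, no manifold locally equivalent to $X_n$ contains one. This proves assertion 2.

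For assertion 1, insert the cobordism of Lemma 3.1 in every chamber and use the product cobordism elsewhere. This joins $X_n$ to $X_0$ by a smooth cobordism homeomorphic to a product. Composing two of these joins any pair. ∎

For example, $\underline d(T^3,\mathfrak t_0)=\frac12$ [BG], so $\kappa(1)=4$. Thus $U$ and $\#_9J$ already give a pair that is not related by corks.

**Proof of the Corollary.** By Lemma 3.1, the $F_{K_n}$ are smooth structures on $F_U$ that are s-cobordant rel boundary. Suppose local changes made $F_{K_n}$ diffeomorphic rel boundary to $F_{K_i}$. Performing them in every chamber would make $X_n$ locally equivalent to $X_i$, so $i=n$. ∎

## 5. Proof of Theorem B

### Results used

Let $Z$ be a closed simply connected smooth 4-manifold with $b^+=1$. Let $c$ be a characteristic class with
$$\dim(c)=\tfrac14\big(c^2-2\chi(Z)-3\sigma(Z)\big)\ge0.$$
Its mod 2 Seiberg–Witten invariant has two values, one on each side of the wall defined by $c$. For a real homology class $a$ with $a^2\ge0$ and $c(a)\ne0$, write $SW_Z(c;a)$ for the value on the side determined by small perturbations and period points near the line $\mathbb Ra$. It depends on $a$ only through this line. It is unchanged by connected sum with a homotopy sphere, by the usual gluing argument [KMT].

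The first three facts below are standard [KM, LL].

* **(S1)** *Wall crossing.* If $a$ and $b$ lie in the closure of the same component of the positive cone and $c(a)c(b)<0$, then $SW_Z(c;a)+SW_Z(c;b)=1$.
* **(S2)** *Positive scalar curvature.* For $R=\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$ with line class $h$, we have $SW_R(c;h)=0$.
* **(S3)** *Adjunction.* If $a$ is represented by a smoothly embedded torus of square zero and $c(a)\ne0$, then $SW_Z(c;a)=0$.
* **(S4)** *Morgan–Szabó* [MS]. For each cork there is a number $\delta$ such that twisting along any embedding of that cork in any such $Z$ preserves $SW_Z(c;a)$ whenever $\dim(c)\ge\delta$.

Morgan and Szabó prove (S4) with $\delta$ depending only on the complexity of an h-cobordism. A cork twist is realized by a fixed h-cobordism rel boundary on the cork, extended by a product. Its complexity is therefore bounded independently of $Z$ and of the embedding [L2, §4]. See [L1, L3] for a treatment by monopole Floer homology.

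We also use the following form of the cork theorem. Let $\varphi$ be an isometry of $H_2(R)$, where $R$ is closed and simply connected. By Wall [Wa], $\varphi$ is induced by an h-cobordism from $R$ to itself. By [CFHS, Ma, Ki], there is then a cork $(C,f)$ in $R$, with $f$ an involution, whose twist $R'$ has a diffeomorphism to $R$ inducing $\varphi$ on $H_2(R')=H_2(R)$. The manifold $C$ constructed there has only handles of index at most two.

### Enclosing a cork in a homotopy torus

The handle slides in the next proof are those used in the proof of the cork theorem.

**Lemma 5.1.** *Let $R$ be a closed simply connected smooth 4-manifold. Let $C\subset R$ be a compact contractible codimension-zero submanifold with handles of index at most two, and let $T\subset R$ be a torus of square zero. After an isotopy of $T$, there is a compact codimension-zero submanifold $M\subset R$, with connected boundary, such that:*

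1. *$C\cup T\subset\operatorname{int}M$, and $T\hookrightarrow M$ is a homotopy equivalence;*
2. *$M$ embeds smoothly in a homotopy 4-sphere.*

*Proof.* By general position and a finger move, arrange that $T$ meets $C$ in a nonempty finite set of parallel copies of cocores of 2-handles. Then $M_1=C\cup\nu T$ is a regular neighborhood of the union of $T$ and a 2-dimensional spine of $C$. It has handles of index at most two, and so has connected boundary. Collapsing $C$ shows that $M_1$ is homotopy equivalent to the wedge of $T$ with some circles.

Extend the handle decomposition of $M_1$ to $R$, without new 0-handles. Let $M_2$ be the union of $M_1$ and all the new 1-handles. It is homotopy equivalent to the wedge of $T$ with circles $x_1,\dots,x_r$. Since $R$ is simply connected, the attaching circles of the remaining 2-handles normally generate $\pi_1M_2$.

Introduce $r$ cancelling pairs of 2- and 3-handles. The map $\pi_1\partial M_2\to\pi_1M_2$ is onto. So a handle slide can multiply the attaching class of a new 2-handle by any conjugate of the attaching class of a remaining 2-handle, or of its inverse. After such slides the new 2-handles represent $x_1,\dots,x_r$. Let $M$ be the union of $M_2$, these $r$ handles and a collar. This gives assertion 1.

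Let $E=M\setminus\operatorname{int}\nu T$, for a thin tubular neighborhood $\nu T$. By excision $H_*(E,\partial\nu T)=0$, so by duality $E$ is a homology cobordism. Moreover $\pi_1\partial M\to\pi_1E$ is onto. Indeed, the corresponding statement holds for $M_1$, because loops can be pushed off its spine, and it persists when 1- and 2-handles are attached.

It follows that $M\cup_{\partial M}(-E)$ is a homology $T^2\times D^2$ with boundary $T^3$, and that its fundamental group is a quotient of $\pi_1M=\mathbb Z^2$. Glue it into $S^4$ in place of a neighborhood of the standard torus, matching meridians. The result is a homology sphere containing $M$. The fundamental group of the standard torus exterior is generated by a meridian, which lies in $T^3$. So the homology sphere has abelian fundamental group, and is simply connected. ∎

### The examples

Enlarge $\mathcal C$ so that it is closed under reversing orientation and inverting the boundary map. Choose $\delta\geq0$ so that (S4) holds for all its members.

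Choose $k\ge1$ with $k^2+k-2\ge\delta$. Put $n=(2k+1)^2+1$ and $R=\mathbb{CP}^2\#n\overline{\mathbb{CP}}{}^2$. Consider the classes
$$x=(2k+1)h-e_1-\dots-e_n,\qquad a=h-e_1.$$
Then $x^2=-1$ and $a^2=0$. The dual $c$ of $x$ is characteristic, and
$$\dim(c)=\frac{n-10}4=k^2+k-2\ge\delta.$$

The reflection $\varphi(y)=y+2(y\cdot x)x$ is an isometry. It sends $x$ to $-x$ and preserves each component of the positive cone. We have $c(h)=2k+1$ and $c(\varphi a)=-c(a)=-2k$. By (S1) and (S2), $SW_R(c;\varphi a)=1$.

Let $(C,f)\subset R$ be a cork realizing $\varphi$ as above, with twist $R'$. Putting $c'=\varphi^*c=-c$, we obtain
$$SW_{R'}(c';a)=1,\qquad c'(a)\ne0,\qquad\dim(c')\ge\delta.\tag{3}$$

In $R$ the class $a$ is represented by a sphere, and hence by a torus $T$. Let $M\supset C\cup T$ be given by Lemma 5.1, and let $M'\subset R'$ be its twist along $C$. Then $M'$ is homotopy equivalent to $T^2$, and a generator of $H_2(M')$ maps to $a$. Twisting $C$ inside the homotopy sphere of Lemma 5.1 shows that $M'$ also embeds in a homotopy sphere.

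Let $X=Q(M')$. It is closed, oriented and aspherical. Let $X^*$ be obtained from $X$ by undoing the twist in one chamber. That chamber becomes a copy of $M$, so $X^*$ contains a smoothly embedded $\pi_1$-injective torus. It remains to show that no manifold $X'$ obtained from $X$ by twists from $\mathcal C$ contains such a torus.

Suppose $\Sigma\subset X'$ is one. By Lemma 2.1 it lifts to a torus $\widehat\Sigma\subset\mathcal D=\mathcal D(M')$, whose group is conjugate to a finite-index subgroup of one chamber group $\mathbb Z^2$. Projecting $\pi_1\mathcal D$ onto this free factor shows that $[\widehat\Sigma]\in H_2(\mathcal D)$ has a nonzero coefficient $q$ at that chamber. Orient $\mathcal D$ so that this chamber is positively oriented.

Apply Lemma 2.2 to the cover $\mathcal D\to X$ and $S=\widehat\Sigma$. Choose $r$ with $S^+\subset\operatorname{int}\mathcal D_r$. Embed the distinguished chamber in $R'$, and every other chamber of $\mathcal D_r$ in a homotopy sphere. By (D2) this gives a smooth embedding
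$$j:\operatorname{int}\mathcal D_r\to Z=R'\,\#\,(\text{homotopy spheres}),\qquad j_*[\widehat\Sigma]=qa.$$

Lemma 2.2 gives a manifold $Z'$, obtained from $Z$ by finitely many twists from $\mathcal C$, in which $qa$ is represented by a smooth torus. By (S3), $SW_{Z'}(c';a)=0$. But by (3) and (S4), applied to each twist in turn, $SW_{Z'}(c';a)=1$. This contradiction proves Theorem B. ∎
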